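\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\dist}{dist}

\title{Uniformly Euclidean metrics and a nodal set of finite area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the zero sets of solutions to divergence form equations
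whose coefficients are only assumed to lie between two positive
constants. Nadirashvili conjectured, and Logunov proved, that the zero
set of a non-constant harmonic function on $\R^3$ has infinite area.
We show that this does not survive a bounded change of the metric.
There is a conformal metric on $\R^3$, uniformly equivalent to the
Euclidean one, which carries a sign-changing harmonic function whose
zero set has finite area.

Consequently, in every dimension $n\geq 3$, the constant in the local
form of Nadirashvili's conjecture cannot be chosen to depend on
ellipticity alone, even for smooth scalar coefficients.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\parindent0cm
\setlength{\parskip}{0.6\baselineskip}

\section{Introduction}

Some thirty years ago, motivated by Yau's conjecture on the nodal sets
of eigenfunctions, Nadirashvili conjectured in \cite{Nad} that the zero
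set of a non-constant harmonic function on $\R^3$ has infinite area.
This was proved by Logunov in \cite{Log} by way of a local statement,
which he established in all dimensions and for all smooth metrics. In
the form given by Logunov and Malinnikova in \cite{LM}, it says that if
$A$ is a smooth, uniformly elliptic matrix field on the unit ball
$B_1\subset\R^n$, then there is $c=c(A)>0$ such that
\begin{equation}
\tag{N}\label{Eq:N}
\divv(A\nabla u)=0\ \text{ and }\ u(0)=0
\quad\Longrightarrow\quad
\cH^{n-1}(\{u=0\}\cap B_1)\geq c.
\end{equation}
The lower bound in Yau's conjecture is a consequence.

There has since been much progress on this estimate. For harmonic
functions, Logunov, Lakshmi Priya and Sartori in \cite{LPS}, and more
recently Wang in \cite{Wang}, give lower bounds that grow with the
doubling index. Li, Wang and Ying study variable coefficients in
\cite{LWY}, where they also ask about coefficients that are not smooth.
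The known proofs of \eqref{Eq:N} rely on the almost monotonicity of the
frequency function. This holds for Lipschitz coefficients by the work
of Garofalo and Lin in \cite{GL}, but for $n\geq3$ the examples of
Pli\'s in \cite{Plis} and Miller in \cite{Miller} rule it out for
H\"older coefficients.

The statement \eqref{Eq:N} itself does not mention derivatives of $A$.
Like the Harnack inequality, it makes sense for bounded measurable
coefficients and keeps its form under bi-Lipschitz changes of
variable. It is therefore natural to ask whether it belongs to the
De Giorgi--Nash--Moser theory, that is, whether $c$ can be taken to
depend only on $n$ and the ellipticity of $A$. In the plane this is so.
Indeed, Li and Ying prove in \cite{LY} a constant lower bound for all
continuous planar functions satisfying the strong maximum principle. In
higher dimensions they obtain, in periodic homogenisation, a bound that
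is independent of the period but depends on the doubling index. To our
knowledge, the question has been open in every dimension $n\geq3$.

We answer it in the negative. In fact, already the original, global
form of the conjecture fails. The following is our main theorem, whose
proof is completed in \S\ref{Sec:Horn}.

\begin{theorem}
\label{Thm:Main}
There exist $\Lambda>1$, a measurable function $a:\R^3\to[1,\Lambda]$
and a continuous weak solution $u$ of $\divv(a\nabla u)=0$ on $\R^3$
which takes both signs and satisfies
\[
\cH^2(\{u=0\})<\infty.
\]
Moreover, $a=1$ in a neighbourhood of $\{u=0\}$, and outside the unit
neighbourhood of a half-line we have $a=1$ and $u>0$.
\end{theorem}

In geometric terms, $u$ is harmonic for the complete conformal metric
$a^2|dx|^2$, which is uniformly equivalent to the Euclidean metric.

The proof has an analytic part and a geometric part. In the first, we
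prescribe the logarithmic size $h$ of a solution on a set $E$ by filling
$E$ with two interlaced trees of highly conducting wires, one at
positive and the other at negative potential. The main requirement is
that $h$ can be increased from every point of $E$ without leaving $E$,
so that current can be supplied from infinity. The zero set wraps
around the negative tree, and its area is roughly the total variation
of $h$ over $E$. The use of high contrast fibres to imitate a network is
familiar in homogenisation. See, for example, the paper \cite{CS} by
Camar-Eddine and Seppecher. Here, the point is to keep the contrast
bounded over arbitrarily many scales.

In the second part, we reduce this total variation. A solid block of
$E$ is replaced by a cavity containing Cantor sets of dimension between
one and two. These have no area but positive capacity, and so they
still control the solution in the cavity. This is the screening effect
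known from the crushed ice problem of Rauch and Taylor in \cite{RT}.
The Cantor sets are supplied through thin cables, and each cable needs
a sheath across which $h$ falls back to its ambient value. The sheaths
cost at most half as much as the block did. They consist almost
entirely of solid blocks at a finer scale, and so the replacement can
be repeated.

In \S\ref{Sec:Land} we introduce the objects that link the two parts,
and in \S\ref{Sec:Res} we state each part precisely. They are proved in
\S\ref{Sec:Ell} and \S\ref{Sec:Thin} respectively.

\section{Scales and landscapes}
\label{Sec:Land}

Throughout this section, we fix parameters $L\geq2$, $\kappa\in(0,1)$
and $C_0\geq2$. Inequalities between gradients are meant
almost-everywhere, and cubes are closed and have arbitrary orientation.
We write $X_t$ for Brownian motion in $\R^3$. We use standard elliptic
theory and potential theory freely, and refer the reader to \cite{GT}
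by Gilbarg and Trudinger and \cite{MP} by M\"orters and Peres.

\subsection{Scales}

\begin{definition}
A \emph{scale} is a positive $L$-Lipschitz function $\rho$, together
with a locally Lipschitz function $\sigma$ such that
\[
\sigma\leq\rho\leq (L/\kappa)\,\sigma
\qquad\text{and}\qquad
|\nabla\log\sigma|\leq\kappa/\rho.
\]
We write $d_\rho$ for the length distance of the metric $|dx|/\rho$.
\end{definition}

Thus $\rho$ may vary quickly, but up to a bounded factor it varies
slowly. Our scales are mostly built from the following profile. For
$b,r>0$ and $t\leq r$, let
\begin{equation}
\label{Eq:Profile}
\sigma_{b,r}(t)=\max\Big\{b,\ \frac\kappa2\min\{t,r/2\}\Big\},
\qquad
\rho_{b,r}(t)=\sigma_{b,r}(t)+\frac L4\,(t-r/2)_+.
\end{equation}
On substituting $t=r-\dist(x,\Gamma)$ for a closed set $\Gamma$, we
obtain a scale, since $\rho=\sigma$ where $t\leq r/2$ and $\sigma$ is
constant elsewhere. It equals $b$ outside the $r$-neighbourhood of
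$\Gamma$. Moreover, with an absolute constant $C$,
\begin{equation}
\label{Eq:ProfEst}
\rho_{b,r}(r)\geq\frac{Lr}{8},
\qquad
\int_0^r\frac{dt}{\rho_{b,r}(t)}\leq\frac C\kappa\log\Big(2+\frac rb\Big).
\end{equation}

\subsection{Landscapes and their cost}

\begin{definition}
A \emph{landscape} consists of a scale $\rho$ on $\R^3$, a locally
Lipschitz function $h:\R^3\to[0,\infty)$ and a non-empty closed set
$E\subset\R^3$ such that:
\begin{enumerate}[{\rm(L1)}]
\item $|\nabla h|\leq1/\rho$,
\item for every $x\in E$,
\[
\limsup_{E\ni y\to x}\frac{h(y)-h(x)}{|y-x|}\geq\frac1{10\rho(x)},
\]
\item for every $x\notin E$, with probability at least $1/C_0$,
Brownian motion started at $x$ satisfies $|h(X_t)-h(x)|<C_0$ until it
first hits $E$ (or for all time, if it never does).
\end{enumerate}
On writing $E^*=\{x:\dist(x,E)\leq\rho(x)/(2L)\}$, the \emph{cost} of a
Borel set $D$ is
\[
m(D)=\int_{D\cap E^*}\frac{dx}{\rho(x)}.
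\]
\end{definition}

Dilating $\R^3$, $\rho$ and $\sigma$ by a common factor preserves these
conditions, and the cost scales like an area.

\subsection{Flat cubes}

\begin{definition}
A cube $Q\subset E$ is \emph{flat} if $\rho$ and $\sigma$ equal the same
constant $s$ on $Q$, and if from every interior point there is a
straight segment to $\partial Q$ along which $h$ increases at rate
$1/s$. Its \emph{size} is its side length divided by $s$. A
\emph{modification} in $Q$ is a landscape, with the same parameters,
that agrees with the given one outside a compact subset of the interior
of $Q$.
\end{definition}

Every cube contained in a flat cube is flat. Since $\partial Q$ remains
in $E$, a modification does not alter the cost outside $Q$, and the new
cost of $Q$ depends only on the data in $Q$. For the same reason, each
component of the complement of the new set $E$ is either an old
component or lies inside $Q$. Condition (L3) concerns one component at
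a time, and the other conditions are local. Therefore, modifications in
a locally finite family of non-overlapping flat cubes can be made
simultaneously.

\section{Main results and applications}
\label{Sec:Res}

\subsection{Realisation and thinning of landscapes}

Our first result says that every landscape is realised by a solution,
with an ellipticity constant that does not depend on the landscape. It
is proved in \S\ref{Sec:Ell}.

\begin{theorem}
\label{Thm:Real}
Given $L$ and $C_0$, there exist $\kappa\in(0,1)$ and $\Lambda,C>1$
with the following property. For every landscape with parameters
$(L,\kappa,C_0)$, there are a measurable $a:\R^3\to[1,\Lambda]$ and a
sign-changing weak solution $u$ of $\divv(a\nabla u)=0$ on $\R^3$ with
\[
\cH^2(\{u=0\})\leq C\,m(\R^3).
\]
Moreover, $a=1$ near $\{u=0\}$, and $a=1$ and $u>0$ outside $E^*$.
\end{theorem}

The second says that large flat cubes can be made arbitrarily cheap. It
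is proved in \S\ref{Sec:Thin}.

\begin{theorem}
\label{Thm:Thin}
There are absolute constants $L$ and $C_0$ such that, for all
$\kappa\in(0,1)$ and $\beta>0$, there is $N=N(\kappa,\beta)\geq1$ with
the following property. In any landscape with parameters
$(L,\kappa,C_0)$, every flat cube $Q$ of size at least $N$ admits a
modification after which its cost is at most $\beta\,m(Q)$.
\end{theorem}

We emphasise the order of the quantifiers. Theorem \ref{Thm:Thin} fixes
$L$ and $C_0$, and then Theorem \ref{Thm:Real} fixes $\kappa$ and
$\Lambda$. The number $\beta$ remains free.

\subsection{Application to the local conjecture}

By rescaling and smoothing, we obtain the following in
\S\ref{Sec:Horn}.

\begin{corollary}
\label{Cor:Local}
There is $\Lambda>1$ such that, for every $n\geq3$ and $c>0$, there are
smooth functions $a:\overline{B_1}\to[1,\Lambda]$ and
$u:\overline{B_1}\to\R$ on the closed unit ball of $\R^n$ with
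\[
\divv(a\nabla u)=0,\qquad u(0)=0,\qquad
\cH^{n-1}(\{u=0\}\cap B_1)<c.
\]
\end{corollary}

Together with the planar result, this shows that for $n\geq 2$, the
estimate \eqref{Eq:N} holds with a constant depending only on
ellipticity if and only if $n=2$. We remark that our $\Lambda$ is
large. We make no assertion about small contrast, about coefficients
with a prescribed modulus of continuity, or about the eigenfunctions of
a fixed metric.

\section{Elliptic problems on networks of wires}
\label{Sec:Ell}

In this section, we prove Theorem \ref{Thm:Real}. Let
\[
\gamma=\frac1{4000L},\qquad \kappa=\frac{\eps\gamma}8,
\]
where $\eps>0$ is small and will be fixed at the end, and consider a
landscape with parameters $(L,\kappa,C_0)$. The constants $c,C$, and
those implicit in $\simeq$, depend only on $L$ and $C_0$. In particular,
they do not depend on $\eps$. By $o(1)$ we mean a quantity that tends
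to $0$ with $\eps$ at a rate depending only on $L$ and $C_0$. We write
\[
\ell=\frac{\rho}{100L},\qquad W=e^{\eps h}\geq1.
\]
The function $\ell$ is $\frac1{100}$-Lipschitz. On $B(x,20\ell(x))$, we
have $\ell\simeq\ell(x)$ and $|h-h(x)|<1$.

\subsection{The network}

Choose a maximal family of \emph{sites} $x_i\in E$ with
$|x_i-x_j|\geq\max\{\ell_i,\ell_j\}/100$ for $i\neq j$, where
$\ell_i=\ell(x_i)$. It is locally finite, and every $y\in E$ is within
$\ell(y)/50$ of a site. Let $W_i=W(x_i)$.

\begin{lemma}
\label{Lem:Tree}
Each index $i$ can be assigned a parent $p(i)$ with
\[
|x_{p(i)}-x_i|\leq\tfrac{11}{10}\ell_i,\qquad
h(x_{p(i)})\geq h(x_i)+\gamma.
\]
Write $j\preceq i$ if $p^k(j)=i$ for some $k\geq0$. Then
$\{j:j\preceq i\}$ is finite, and
\[
\sum_{j\preceq i}W_j\ell_j\leq C(\eps)\,W_i\ell_i.
\]
\end{lemma}

\begin{proof}
Maximise $h(y)-|y-x_i|/(20\rho(x_i))$ over
$E\cap\overline B(x_i,\ell_i)$. By (L2), a maximiser $y$ cannot lie in
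the open ball. Hence $|y-x_i|=\ell_i$ and $h(y)\geq h(x_i)+2\gamma$.
Let $x_{p(i)}$ be a site within $\ell(y)/50$ of $y$. By (L1),
$h(x_{p(i)})\geq h(y)-\gamma$.

Each index has boundedly many children and $h\geq0$, so it has finitely
many descendants. Let $K=L/\kappa$. From a site to its parent,
$\log\sigma$ changes by at most $\kappa$. So if $p^k(j)=i$, then
\[
K^{-1}e^{-\kappa k}\leq\ell_j/\ell_i\leq Ke^{\kappa k},\qquad
|x_j-x_i|\leq2kKe^{\kappa k}\ell_i,\qquad
W_j\leq e^{-\eps\gamma k}W_i.
\]
By the separation of the sites, there are at most
$C(1+k)^3K^6e^{6\kappa k}$ such $j$. The sum is therefore at most
$CK^7W_i\ell_i\sum_k(1+k)^3e^{(7\kappa-\eps\gamma)k}$, and this series
converges.
\end{proof}

Next, we embed two disjoint copies of this forest. Choose points
$x_i^+,x_i^-\in B(x_i,\ell_i/1000)$ one at a time, so that each new
point is at distance at least $c\ell_i$ from the affine span of any
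three or fewer earlier points in $B(x_i,20\ell_i)$. There are boundedly
many such spans, so this is possible by comparing volumes. Any four
nearby points are then uniformly affinely independent. Consequently,
the segments $[x_i^\pm,x_{p(i)}^\pm]$ are uniformly separated at the
local scale, except for those with a common endpoint, which meet at
angles bounded from below.

Fix small constants $c_2\ll c_1$. Let $T^\pm$ be the union of the closed
balls $\overline B(x_i^\pm,c_1\ell_i)$ and the solid cylinders of radius
$c_2\ell_i$ about the segments $[x_i^\pm,x_{p(i)}^\pm]$. Set
$T=T^+\cup T^-$ and $\Omega=\R^3\setminus T$. We call the middle third
of each cylinder a \emph{rod}, denoted $R_i^\pm$. What remains of $T$
falls into \emph{nodes} $Y_i^\pm$, each a ball with boundedly many
stubs. After rescaling by $\ell_i$, the configurations near $x_i$ range
over a compact family of Lipschitz configurations. Hence the
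Poincar\'e, trace and extension inequalities for nodes, rods and $T$,
as well as Harnack chains and boundary H\"older estimates in $\Omega$,
have uniform constants at the local scale.

\subsection{The ideal potential}

Let $\tau$ be the time at which Brownian motion first hits $T$.

\begin{lemma}
\label{Lem:BM}
For every $x\in\R^3$ and small $\eps$,
\[
\Ex_x\exp\Big(\eps\sup_{t<\tau}|h(X_t)-h(x)|\Big)\leq1+C\eps.
\]
\end{lemma}

\begin{proof}
From a point $y\in E$, Brownian motion hits a node before leaving
$B(y,\ell(y))$ with probability at least $c$. On combining this with
(L3), we see that from any starting point, with probability at least
$c$, the value of $h$ changes by less than $C_0+1$ before time $\tau$.
By the strong Markov property, the supremum exceeds $k(C_0+1)$ with
probability at most $(1-c)^k$.
\end{proof}

Let $\omega^\pm(x)$ be the probability that $\tau<\infty$ and
$X_\tau\in T^\pm$. Write $\delta^\pm=\dist(\cdot,T^\pm)/\ell$ and
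$\delta=\min\{\delta^+,\delta^-\}$. Fix a small $\delta_2>0$ so that the
sets $\{\delta^\pm\leq3\delta_2\}$ are disjoint. By the Harnack
inequality, there is $\eta\in(0,1/2)$ with $\omega^+\geq2\eta$ on
$\{\delta^-=\delta_2\}$. Let $\omega=\omega^+-\eta\,\omega^-$. By the
boundary H\"older estimate, there is $\delta_1\in(0,\delta_2)$ such that
\begin{equation}
\label{Eq:Signs}
\omega\geq\eta\ \text{ on }\{\delta^-=\delta_2\}\cup\{\delta^+\leq\delta_1\},
\qquad
\omega\leq-\eta/2\ \text{ on }\{\delta^-\leq\delta_1\}.
\end{equation}
The numbers $\delta_1,\delta_2,\eta$ do not depend on $\eps$.

Define $U$ on $T$ to be $W_i$ on $Y_i^+$, $-\eta W_i$ on $Y_i^-$, and
affine along each rod. Extend it to $\Omega$ by
$U(x)=\Ex_x[U(X_\tau);\tau<\infty]$. On $T$, we have
$|U-W\omega|\leq C\eps W$. Hence, by Lemma \ref{Lem:BM},
\begin{equation}
\label{Eq:Ideal}
|U-W\omega|\leq C\eps W\quad\text{on }\R^3.
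\end{equation}
The function $U$ is harmonic in $\Omega$, continuous, and locally
Lipschitz on $T$. By the Caccioppoli inequality, it lies in
$H^1_{\rm loc}(\R^3)$, and the $L^2$ norm of its gradient on
$B(x_i,10\ell_i)$ is at most $CW_i\ell_i^{1/2}$.

Choose functions $\phi_i^\pm\geq0$ which equal $1$ on $Y_i^\pm$, decrease
affinely to $0$ along the adjacent rods, and vanish on the rest of $T$.
We take them to be supported in $B(x_i,3\ell_i)\setminus T^\mp$, with
$|\nabla\phi_i^\pm|\leq C/\ell_i$. For $u\in H^1_{\rm loc}$, define the
\emph{leakage}
\[
q_i^\pm(u)=\pm\int_\Omega\nabla u\cdot\nabla\phi_i^\pm.
\]
Let $\pm D_i^\pm(u)$ be the mean of $u$ over the end of $R_i^\pm$ at
$Y_{p(i)}^\pm$, minus its mean over the end at $Y_i^\pm$. Let
$\lambda_i^\pm\simeq\ell_i$ be the cross-sectional area of $R_i^\pm$
divided by its length.

\begin{lemma}
\label{Lem:Leak}
For small $\eps$, we have $q_i^\pm(U)\simeq W_i\ell_i$ and
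$D_i^\pm(U)\simeq\eps W_i$.
\end{lemma}

\begin{proof}
The second assertion follows from
$\gamma\leq h(x_{p(i)})-h(x_i)\leq1$.

The function $1-\omega$ is non-negative, harmonic in $\Omega$, zero on
$T^+$ and at least $1$ on $T^-$. Hence it is subharmonic away from
$T^-$, and $q_i^+(\omega)$ is the integral of $\phi_i^+$ against its
Riesz measure. The Harnack inequality and the Hopf lemma, applied on a
spherical cap of $\partial Y_i^+$, give $q_i^+(\omega)\geq c\ell_i$. The
same argument for $\omega+\eta$ gives $q_i^-(\omega)\geq c\ell_i$. The
Caccioppoli inequality gives $q_i^\pm(\omega)\leq C\ell_i$.

By \eqref{Eq:Ideal}, the function $U-W_i\omega$ is bounded by
$C\eps W_i$ on $B(x_i,10\ell_i)$, and on the part of $T$ in this ball
it is $C\eps W_i/\ell_i$-Lipschitz. Using the Caccioppoli inequality
once more, we obtain $|q_i^\pm(U-W_i\omega)|\leq C\eps W_i\ell_i$.
\end{proof}

A rod must carry the total leakage of the nodes below it. This
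suggests giving it the conductivity
\begin{equation}
\label{Eq:Cond}
\alpha_i^\pm(u)=\frac{1}{\lambda_i^\pm D_i^\pm(u)}\sum_{j\preceq i}q_j^\pm(u).
\end{equation}
By Lemmas \ref{Lem:Tree} and \ref{Lem:Leak}, there are $A_0=c/\eps$ and
$A_1=A_1(\eps,L,C_0)$ such that $2A_0\leq\alpha_i^\pm(U)\leq A_1/2$ for
all $i$. We assume that $A_0\geq1$, and we set
\[
\Lambda=A_1^2/\eps^4.
\]

\subsection{The correction}

Let $\cI$ be a finite set of indices which contains the descendants of
each of its members, and let $T'$ be the union of the nodes and rods
whose indices are not in $\cI$. Given numbers $a_i^\pm\in[A_0,A_1]$ for
$i\in\cI$, set $a_i^\pm=A_0$ for $i\notin\cI$, and define
\[
a=1\ \text{ on }\Omega,\qquad a=a_i^\pm\ \text{ on }R_i^\pm,\qquad
a=\Lambda\ \text{ on the nodes}.
\]
Let $H$ be the space of $v\in L^6(\R^3)$ with $\nabla v\in L^2$ which
vanish on $T'$ and have mean zero on every node. Since $U$ is harmonic
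in $\Omega$, the integral $\int a\nabla U\cdot\nabla\phi$, for compactly
supported $\phi\in H$, depends only on the values of $\phi$ near the
bounded set $T\setminus T'$. It therefore extends to a bounded
functional on $H$. By the Lax--Milgram theorem, there is $v\in H$,
depending continuously on the $a_i^\pm$, such that $u=U+v$ satisfies
\begin{equation}
\label{Eq:Var}
\int a\nabla u\cdot\nabla\phi=0
\quad\text{for all compactly supported }\phi\in H.
\end{equation}
The function $v$ is harmonic in $\Omega$. Outside a compact set, $|v|$
is subharmonic and in $L^6$, and so $v\to0$ at infinity.

\begin{proposition}
\label{Prop:Corr}
Uniformly in $\cI$, in the $a_i^\pm$ and in $i$,
\[
|q_i^\pm(v)|\leq o(1)\,W_i\ell_i,\qquad
|D_i^\pm(v)|\leq o(1)\,\eps W_i,
\]
and $|v|\leq o(1)\,W$ on $\{\delta\geq\eps^{1/6}\}$.
\end{proposition}

\begin{proof}
Let
\[
\mathcal N=\sup_i\ W_i^{-1}\ell_i^{-3/2}\|v\|_{L^2(B(x_i,10\ell_i))},
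\qquad \Theta=1+\mathcal N.
\]
These are finite because $W\geq1$ and $v\to0$ at infinity. We state the
local estimates at an arbitrary site, normalised so that $x_i=0$ and
$\ell_i=W_i=1$, and we write $B_r=B(0,r)$.

First, we treat the nodes. Let $\chi$ be a cutoff supported in $B_2$,
equal to $1$ on $Y=Y_i^\pm$ and to $0$ on all other nodes. Then
$\chi^2v\in H$. Both $\nabla U$ and $\nabla\chi$ vanish on the nodes, so
\eqref{Eq:Var} gives
\[
\int a\chi^2|\nabla v|^2
\leq CA_1\int\big(\chi^2|\nabla U|^2+|\nabla\chi|^2v^2\big)
\leq CA_1\Theta^2.
\]
Since $a=\Lambda$ on $Y$ and $v$ has mean zero there,
\begin{equation}
\label{Eq:Node}
\|v\|_{H^1(Y)}\leq C\eps^2A_1^{-1/2}\,\Theta.
\end{equation}

Next, we treat the rods. Extend $v$ from each node to a function
supported in a small neighbourhood of that node, and let $v_0$ be the
sum of these extensions. It vanishes on $T'$, and
$A_1\|v_0\|_{H^1(B_{10})}^2\leq C\eps^4\Theta^2$ by \eqref{Eq:Node}. The
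function $w=v-v_0$ vanishes on all nodes. Now let $\chi$ be a cutoff
which is supported in $B_{10}$, equals $1$ on $B_4$, and is constant on
each rod. Then $\chi^2w\in H$. As $U$ is affine along each rod and
$\chi^2w$ vanishes at both ends, the integral of
$\nabla U\cdot\nabla(\chi^2w)$ over each rod is zero. Hence
\eqref{Eq:Var} gives
\[
\int a\chi^2|\nabla w|^2
\leq C\int_\Omega\big(\chi^2|\nabla U|^2+|\nabla\chi|^2w^2\big)
+CA_1\int\chi^2|\nabla v_0|^2\leq C\Theta^2.
\]
On the rods, $a\geq c/\eps$. On applying this estimate at the
neighbouring sites as well, we obtain
\begin{equation}
\label{Eq:Rod}
\|v\|_{H^1(B_4)}\leq C\Theta,\qquad
\|v\|_{H^1(T\cap B_5)}\leq C\sqrt\eps\,\Theta.
\end{equation}

Lastly, we treat $\Omega$. Extend $v|_T$ to $B_4$ with $H^1$ norm at
most $C\sqrt\eps\,\Theta$, and let $v_1$ be the harmonic function in
$\Omega\cap B_4$ with the boundary values of this extension. Then
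$\|v_1\|_{H^1}\leq C\sqrt\eps\,\Theta$. The difference $v_2=v-v_1$ is
harmonic and vanishes on $\partial T\cap B_4$, so
$|v_2|\leq C\Theta\,\delta^{c}$ in $\Omega\cap B_3$. Let
$\theta=\eps^{1/6}$. Using the mean value property for $v_1$, and
undoing the normalisation, we find that
\[
|v|\leq C\big(\theta^{-3/2}\sqrt\eps+\theta^{c}\big)\Theta W=o(1)\,\Theta W
\quad\text{on }\{\delta=\theta\}.
\]
In $\{\delta>\theta\}$, the function $v$ is bounded and harmonic, and it
tends to $0$ at infinity. On stopping Brownian motion at
$\{\delta=\theta\}$ and applying Lemma \ref{Lem:BM}, we obtain
$|v|\leq o(1)\,\Theta W$ on all of $\{\delta\geq\theta\}$.

In normalised terms, the set $\{0<\delta<\theta\}\cap B_{10}$ has volume
at most $C\theta$. By \eqref{Eq:Rod} at the nearby sites and the Sobolev
inequality, the $L^2$ norm of $v$ on $\{\delta<\theta\}\cap B_{10}$ is
at most $C(\theta^{1/3}+\sqrt\eps)\Theta$. Altogether,
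$\mathcal N\leq o(1)(1+\mathcal N)$, and so $\mathcal N=o(1)$ and
$\Theta\leq2$.

This proves the pointwise bound, and the bound on $D_i^\pm(v)$ follows
from \eqref{Eq:Node} and the trace inequality. Since now
$\|v_2\|_{L^2}=o(1)$, the Caccioppoli inequality gives
$\|\nabla v\|_{L^2(\Omega\cap B_3)}=o(1)$, which bounds $q_i^\pm(v)$.
\end{proof}

\subsection{Existence of the solution and its zero set}

We use the following upper bound, due to Donnelly and Fefferman in
\cite{DF}. See also \cite{Han} by Han and Theorem 1.1 in \cite{LPS}. If
$B\subset\R^3$ is a ball of radius $r$ and $u\not\equiv0$ is harmonic in
$2B$, then
\begin{equation}
\label{Eq:DF}
\cH^2(\{u=0\}\cap B)\leq Cr^2\Big(1+\log\frac{\sup_{2B}|u|}{\sup_B|u|}\Big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{Thm:Real}]
By Lemma \ref{Lem:Leak} and Proposition \ref{Prop:Corr}, for small
$\eps$ the map $(a_i^\pm)_{i\in\cI}\mapsto(\alpha_i^\pm(u))_{i\in\cI}$
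sends the cube $[A_0,A_1]^{2|\cI|}$ continuously into itself. Take a
fixed point, which exists by Brouwer's theorem. For $i\in\cI$, on
omitting the superscripts on the right, \eqref{Eq:Cond} gives
\[
\pm\int a\nabla u\cdot\nabla\phi_i^\pm
=q_i(u)-a_i\lambda_iD_i(u)+\sum_{p(j)=i}a_j\lambda_jD_j(u)=0.
\]
A compactly supported $H^1$ function vanishing on $T'$ is the sum of an
element of $H$ and a linear combination of these $\phi_i^\pm$. Hence
\eqref{Eq:Var} holds for every such function.

Next, we determine the sign of $u$. By \eqref{Eq:Signs},
\eqref{Eq:Ideal} and Proposition \ref{Prop:Corr}, we can fix $\eps$ so
small that $|u|\leq2W$ on $\{\delta\geq\delta_1/4\}$ and
\begin{equation}
\label{Eq:Signs2}
u\geq\frac\eta2W\ \text{ on }\{\delta^-=\delta_2\}\cup\{\delta^+=\delta_1\},
\qquad
u\leq-\frac\eta4W\ \text{ on }\{\delta^-=\delta_1\}.
\end{equation}
Let $O=\{\delta^->\delta_2,\ \delta^+>\delta_1\}$, with exit time $\tau'$.
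For $x\in O$, we have $u(x)=\Ex_x[u(X_{\tau'});\tau'<\infty]$. Indeed,
this holds for $U$ by the strong Markov property, and for $v$ because it
tends to $0$ at infinity. Thus $u\geq0$ in $O$.

In the tube $\{\delta^\pm<\delta_1\}$, we have $\pm U\geq cW\geq c$.
Since $v\to0$ at infinity, the restriction of $(\mp u)_+$ to this tube
has bounded support. It vanishes on $T'$ and near the boundary of the
tube. On using it as a test function, we find that it is zero. Thus
$\pm u\geq0$ in $\{\delta^\pm<\delta_1\}$.

Now let $\cI$ increase to the set of all indices. Every compact set is
eventually disjoint from $T'$, and the functions $u$ are locally bounded
in $L^2$ by the proof of Proposition \ref{Prop:Corr}. Along a
subsequence, each $a_i^\pm$ converges. By the Caccioppoli and
De Giorgi--Nash estimates, we may assume that the solutions converge
weakly in $H^1_{\rm loc}$ and locally uniformly. The limits $a$ and $u$
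satisfy $1\leq a\leq\Lambda$ and $\divv(a\nabla u)=0$ on $\R^3$, along
with all of the inequalities above. In particular, $u$ changes sign. By
the strong maximum principle, $u>0$ on $\{\delta^-\geq\delta_2\}$ and
$u<0$ on $\{\delta^-\leq\delta_1\}$. So
\[
\{u=0\}\subset S:=\{\delta_1<\delta^-<\delta_2\}\subset\Omega.
\]
Since $\{\delta\leq\delta_2\}\subset E^*$, the last assertions of the
theorem follow.

It remains to bound the area. Cover $S$ by balls centred in $S$, using
boundedly many of radius $\delta_1\ell_i/10$ near each site $x_i$. From
the centre of such a ball, move straight towards the nearest point of
$T^-$ until $\delta^-=\delta_1$. At that point, $|u|\geq cW_i$ by
\eqref{Eq:Signs2}. In the $\delta_1\ell_i/2$-neighbourhood of this
segment, $u$ is harmonic and $|u|\leq CW_i$. By the three balls
inequality, the logarithm in \eqref{Eq:DF} is at most $C$. Therefore,
\begin{equation}
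\label{Eq:Area}
\cH^2(\{u=0\})\leq C\sum_i\ell_i^2\leq C\,m(\R^3),
\end{equation}
where the last step holds because the balls $B(x_i,\ell_i/200)$ are
disjoint and lie in $E^*$.
\end{proof}

\section{The thinning of flat cubes}
\label{Sec:Thin}

In this section, we prove Theorem \ref{Thm:Thin} by iterating the
following single step.

\begin{proposition}
\label{Prop:Step}
There are absolute constants $L$, $C_0$ and $c_0>0$ such that the
following holds for all $\kappa\in(0,1)$, $N_1\geq1$ and $\zeta>0$.
Every flat cube $Q$ of sufficiently large size contains in its interior
a cube $V$ with $|V|\geq c_0|Q|$, and admits a modification which
changes nothing outside the interior of $V$, such that:
\begin{enumerate}[{\rm(i)}]
\item the new cost of $V$ is at most half of its old cost, and
\item all of the new cost of $V$, except for at most $\zeta$ times its
old cost, is carried by finitely many non-overlapping flat cubes of
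size $N_1$ contained in $V$.
\end{enumerate}
The size required of $Q$ depends only on $\kappa$, $N_1$ and $\zeta$.
\end{proposition}

The proof occupies the next three subsections. It involves a large
number $g_0$, chosen in terms of $N_1$ and $\zeta$, and a parameter $s$
which tends to infinity with the size of $Q$. Here $C$ denotes an
absolute constant, while $C'$ and the symbols $O$ and $o$ may depend on
$L$, $\kappa$, $N_1$ and $g_0$.

\subsection{The cavity and its wall}

Let $S$ be the size of $Q$, and choose $s=3^J$, with $J$ an integer, so
that $10^{-5}S/3<s\leq10^{-5}S$. After a dilation, $\rho=s$ on $Q$. We
write $h_0$ for the given function $h$.

First, we find a region in which $h_0$ is almost affine. Let $R=Ss/8$,
let $\nu$ be the direction of an ascending segment from the centre
$z_0$ of $Q$, and let $z_1=z_0+R\nu$. The function $sh_0$ is
$1$-Lipschitz on $Q$. On comparing with its values at $z_1\pm R\nu$, we
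find that
\[
|sh_0(z_1+y)-sh_0(z_1)-\nu\cdot y|\leq\frac{|y|^2}{2R}.
\]
Let $|y|\leq R/1000$, and let $\nu'$ be an ascending direction at
$z_1+y$. Applying this inequality at $y$ and at $y+R\nu'/1000$ gives
$1-\nu\cdot\nu'\leq1/400$, so that $|\nu-\nu'|\leq1/10$. Where $h_0$ is
differentiable, $s\nabla h_0=\nu'$. Choose coordinates in which
$\nu=(1,1,1)/\sqrt3$. Then, on $B(z_1,R/1000)$,
\begin{equation}
\label{Eq:Affine}
\partial_kh_0\geq\frac{2}{5s}\quad(k=1,2,3),
\qquad h_0\geq\frac S{10},
\end{equation}
where the second bound uses $h_0(z_0)\geq0$.

Let $V'\subset V$ be the coordinate cubes centred at $z_1$ with sides
$s^2$ and $s^2+2t_0$, where $t_0=(s-1)/\kappa$. For large $s$, they lie
in $B(z_1,R/1000)$. Moreover, $|V|\geq c_0|Q|$, and the old cost of $V$
is at least $s^5$.

The \emph{wall} is the part of $V$ on which
$t=\dist(x,\R^3\setminus V)\leq t_0$. We keep it in $E$, and there we
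define
\[
\rho=\sigma=s-\kappa t,\qquad h=h_0-\psi(t),\qquad
\psi(t)=\int_0^t\Big(\frac1{s-\kappa t'}-\frac1s\Big)dt'.
\]
Since $\psi'=1/\rho-1/s$, condition (L1) holds. To verify (L2) at a
point of the wall with $\rho\leq s/3$, move towards a nearest face of
$V$. Then $h$ increases at rate at least $1/\rho-2/s\geq1/(3\rho)$. If
$\rho>s/3$, move in a positive coordinate direction parallel to a
nearest face. Then $t$ does not increase, and by \eqref{Eq:Affine}, $h$
increases at rate at least $2/(5s)\geq1/(10\rho)$.

The wall has cost $O(s^4\log s)$. On $\partial V'$, we have
$\rho=\sigma=1$ and $h=f$, where
\[
f=h_0-\psi(t_0),\qquad 0\leq\psi(t_0)\leq\kappa^{-1}\log s.
\]
On $V'$, the function $f$ is $1/s$-Lipschitz and attains its maximum at
a corner $z_*$.

\subsection{The tree of cables}

We define families $\cP_j$ of triadic subcubes of $V'$ of side
$l_j=3^j$, for $0\leq j\leq2J$. Let $\cP_{2J}=\{V'\}$. If $j>J$, the
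\emph{children} of $P\in\cP_j$ are all of its $27$ subcubes of side
$l_{j-1}$. If $1\leq j\leq J$, they are only the $8$ at its corners. The
children make up $\cP_{j-1}$. Thus
\begin{equation}
\label{Eq:Count}
\#\cP_j=s^6/l_j^3\quad(j\geq J),\qquad
\#\cP_j=s^38^{J-j}\quad(j\leq J).
\end{equation}
Let $r_j=l_j^{2/3}/100$. A \emph{cable} of generation $j\geq1$ is the
open $r_j$-neighbourhood of a segment, its axis, of length at most
$\sqrt3\,l_j$. By \eqref{Eq:ProfEst}, for the profile $\rho_{1,r_j}$
about the axis, the $d_\rho$-diameter of a cable is at most
\[
d_j:=\frac{1400}{L}\,l_j^{1/3}+\frac C\kappa\,j.
\]
Define
\[
g_j=g_0+d_1+\dots+d_j,\qquad G=2g_{2J},\qquad
H_P=\max_Pf-G+g_j\quad(P\in\cP_j).
\]
For $j\geq1$, we have $g_j\leq Cl_j^{1/3}/L+C'j^2$, and $G$ is of order
$s^{2/3}$. If $P'$ is a child of $P\in\cP_j$, then
$H_{P'}\leq H_P-d_j$.

To a scale $\rho$ on $V'$, we associate the function
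\[
F(x)=\max_{y\in\partial V'}\big(f(y)-d_\rho(x,y)\big),
\]
where distances are measured within $V'$. We start with $\rho=\sigma=1$
and insert cables. This only increases $\rho$, and hence $F$.

We treat the cubes of generation at least $1$ in order of decreasing
$H_P$, so that parents precede their children. When its turn comes,
$P\in\cP_j$ will have an \emph{anchor} $z_P$ with $F(z_P)\geq H_P$. The
anchor of $V'$ is $z_*$, and for any other $P$ it lies within $r_{j+1}$
of the centre of $P$. Let $A=\{F\geq H_P\}$, for the current function
$F$. For each child $P'$, consider the closed ball of radius $r_j$ about
its centre.
\begin{enumerate}[(a)]
\item If this ball meets $A$, let $z_{P'}$ be a point of the
intersection.
\item Otherwise, slide the ball straight towards $z_P$ until it first
touches $A$. Its interior sweeps out a cable. Let $z_{P'}$ be the centre
of $P'$.
\end{enumerate}
Let $\cC_P$ be the union of the cables obtained in this way, and let
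$\Gamma$ be the union of their axes. On $\cC_P$, replace the scale by
the profile \eqref{Eq:Profile} with $b=1$, $r=r_j$ and
$t=r_j-\dist(x,\Gamma)$. Each cable touches $A$, and so afterwards
$F\geq H_P-d_j$ on $\overline{\cC_P}$. In particular,
$F(z_{P'})\geq H_{P'}$ in both cases, as required.

\begin{lemma}
\label{Lem:Cables}
For large $s$, the sets $\cC_P$ are pairwise disjoint and their closures
do not meet $\partial V'$. The final function $F$ satisfies $F=f$ on
$\partial V'$, and
\[
H_P-d_j\leq F\leq H_P\quad\text{on }\overline{\cC_P},\qquad P\in\cP_j.
\]
Moreover, for $x\in V'$ outside $\cC=\bigcup_P\cC_P$,
\begin{equation}
\label{Eq:Upper}
F(x)\leq\max\Big\{f(x)-\tfrac12\dist(x,\partial V'),\
\max_P\big(H_P-\dist(x,\cC_P)\big)\Big\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $y\in V'$ be within $r_j$ of a segment joining $z_P$ to the centre
of a child of $P\in\cP_j$. We claim that
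\begin{equation}
\label{Eq:Below}
H_P<f(y)+\tfrac12\dist(y,\partial V').
\end{equation}
If $P\neq V'$, then $y$ lies in $P$ at distance at least $l_j/7$ from
$\partial P$, while $H_P\leq f(y)+\sqrt3\,l_j/s$. If $P=V'$, then
$|y-z_*|\leq12(\dist(y,\partial V')+r_{2J})$ and
$H_P\leq f(y)+|y-z_*|/s-G/2$, where $r_{2J}/s\leq s^{1/3}=o(G)$. The
claim follows in both cases.

Since $F\geq f$ on $\partial V'$, it follows from \eqref{Eq:Below} that
a sliding ball is stopped before it reaches $\partial V'$. Thus
$\overline{\cC_P}$ lies in the interior of $P$ in all cases. Two of our
cubes are either nested or non-overlapping. The cables of the ancestors
of $P$ lie in the set $A$ used for $P$, and $\cC_P$ avoids $A$. This
proves disjointness.

Next, we show that inserting $\cC_P$ replaces $F$ by a function that is
at most $\max\{F,H_P\}$. Consider a path from $x$ to $y\in\partial V'$.
If it avoids $\overline{\cC_P}$, its length is unchanged. If not, let
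$x'$ be its last point in $\overline{\cC_P}$. Then $f(y)$ minus the new
length is at most the old value of $F(x')$. This is at most $H_P$,
because $\cC_P$ avoids $A$. As the levels $H_P$ are treated in
decreasing order, the bound $F\leq H_P$ on $\overline{\cC_P}$ persists
to the end.

Outside $\cC$, we have $\rho=1$. So an optimal path from $x\notin\cC$ is
straight until it meets $\overline\cC\cup\partial V'$, and $F$ increases
along it at unit rate. If it never meets $\overline\cC$, it is a single
segment, and $F(x)\leq f(x)-\frac12\dist(x,\partial V')$. This proves
\eqref{Eq:Upper}. Lastly, for $x\in\partial V'$ and
$y\in\overline{\cC_P}$, \eqref{Eq:Below} gives $H_P-|x-y|<f(x)$. By
\eqref{Eq:Upper}, $F=f$ on $\partial V'$.
\end{proof}

Let $e=F-f+G$. This function is $2$-Lipschitz, and it is at least $g_0$
on $\overline\cC$, on $\partial V'$ and at the anchors of the cubes in
$\cP_0$. For a threshold $e_0\in[4N_1,g_0-2]$, to be chosen below, we
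complete the modification by setting
\[
E\cap V'=\{e\geq e_0\},\qquad h=\max\{F,\ f-G+e_0\}\ \text{ on }V'.
\]
Then $E$ contains $\partial V'$, a neighbourhood of $\overline\cC$, and
every cube in $\cP_0$.

\begin{lemma}
For large $s$, and with an absolute constant $C_0$, this defines a
landscape.
\end{lemma}

\begin{proof}
By Lemma \ref{Lem:Cables}, $\rho$ is a scale and $h$ is continuous
across $\partial V'$. By \eqref{Eq:Affine}, $h\geq f-G\geq0$ on $V$. On
$E\cap V'$ we have $h=F$, while on $V'\setminus E$ we have $\rho=1$ and
$|\nabla h|\leq1/s$. Thus (L1) holds.

We have checked (L2) on the wall, which includes $\partial V'$. At an
interior point $x$ of $V'$ in $E$, follow an optimal path, along which
$F$ increases at rate $1/\rho$. If $e(x)>e_0$, the path stays in $E$ for
a short time by continuity. If $e(x)=e_0$, then $\rho=1$ near $x$, and
so $e$ increases along the path. Thus (L2) holds.

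Lastly, let $x\in V'\setminus E$, and let $P\in\cP_J$ contain $x$. The
set $E$ contains the product of three middle-third Cantor sets
inscribed in $P$. This product has dimension $\log8/\log3>1$, and hence
it has positive Newtonian capacity by Frostman's theorem. By scaling,
Brownian motion from $x$ hits it before leaving $B(x,4s)$ with
probability at least an absolute constant. Until the motion hits $E$, it
stays in $V'$ and $h-f$ is constant along it, so on this event $h$
changes by at most $4$. This is (L3).
\end{proof}

\subsection{The cost}

\begin{proof}[Proof of Proposition \ref{Prop:Step}]
We have $E^*\cap V'\subset\{e\geq e_0-1\}\subset\{e\geq0\}$. Let
$Z=\{e\geq0\}\setminus\cC$, and note that $\rho=1$ on $Z$. By
\eqref{Eq:Upper}, each point of $Z$ lies within $2G$ of $\partial V'$,
or within
\[
w_j=2g_j+4l_j/s
\]
of some $\cC_P$ with $P\in\cP_j$. The points of the first kind have
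volume $O(s^4G)=o(s^5)$.

The $w$-neighbourhood of $\cC_P$, with $\cC_P$ removed, has volume at
most $C(l_j+w)(r_j+w)w$. Since $l_j\leq s^2$, we have
$w_j\leq C'l_j^{1/2}$. So, for $w=w_j$, this volume is at most
\[
Cl_jr_jw_j+C'l_jw_j^2
\leq\frac CL\,l_j^2+C'\big(l_j^{7/4}+l_j^{8/3}/s\big).
\]
By \eqref{Eq:ProfEst}, the cost of $\cC_P$ itself is at most
$C'l_jr_j\,j\leq C'l_j^{7/4}$. Since $8<9$, \eqref{Eq:Count} gives
\begin{equation}
\label{Eq:Sums}
\sum_j\#\cP_j\,l_j^2\leq Cs^5,\qquad
\sum_j\#\cP_j\,\big(l_j^{7/4}+l_j^{8/3}/s\big)=o(s^5).
\end{equation}
Therefore the wall and the cables have cost $o(s^5)$, and
$|Z|\leq(C/L+o(1))s^5$ with an absolute constant $C$. We now fix $L$ so
that $C/L\leq1/4$. This proves (i) for large $s$.

For (ii), take a grid of cubes of side $N_1$. A grid cube is flat if it
lies in $E$ and in the interior of $V'$ and does not meet
$\overline\cC$, because optimal paths cross it in straight lines. A
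point of $E^*\cap Z$ that is not covered by such cubes is either within
$2N_1$ of $\partial V'\cup\cC$, or satisfies $|e-e_0|\leq4N_1$. By the
volume bound above and \eqref{Eq:Sums}, the points of the first kind
have volume $o(s^5)$. On averaging over $e_0\in[4N_1,g_0-2]$, we find a
threshold for which the points of the second kind have volume at most
\[
\frac{8N_1}{g_0-2-4N_1}\,|Z|.
\]
We choose $g_0$ so that this fraction is at most $\zeta$. Since
$|Z|\leq s^5/2$ for large $s$, (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Thin}]
Fix $\kappa$, and let $\beta_*\leq1$ be the infimum of those $\beta$ for
which a number $N(\kappa,\beta)$ exists. Let $\beta>\beta_*$ and
$\zeta>0$, and apply Proposition \ref{Prop:Step} with
$N_1=N(\kappa,\beta)$ to a flat cube $Q$ of large size. If the size is
large enough, then all of $Q\setminus V$, except for a volume
$\zeta|Q|$, is also tiled by flat cubes of size $N_1$. We modify all of
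these cubes, inside and outside $V$, so as to multiply their costs by
at most $\beta$. In terms of the original cost $m$, the resulting cost
of $Q$ is at most
\[
\beta\Big(m(Q)-\frac12m(V)\Big)+2\zeta\,m(Q)
\leq\Big(\beta\Big(1-\frac{c_0}2\Big)+2\zeta\Big)m(Q).
\]
On letting $\beta\to\beta_*$ and $\zeta\to0$, we obtain
$\beta_*\leq(1-c_0/2)\beta_*$. Hence $\beta_*=0$.
\end{proof}

\section{A landscape of finite cost}
\label{Sec:Horn}

We now take $L$ and $C_0$ from Theorem \ref{Thm:Thin}, and then $\kappa$
and $\Lambda$ from Theorem \ref{Thm:Real}. In this section, $C$ may
depend on these numbers.

\subsection{The horn}

\begin{proposition}
\label{Prop:Horn}
There is a landscape with parameters $(L,\kappa,C_0)$ and
$m(\R^3)<\infty$, for which $E^*$ lies in the unit neighbourhood of a
half-line.
\end{proposition}

\begin{proof}
Let $N_n=N(\kappa,2^{-n})$, and let $r_0>0$ be small. Choose a smooth,
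positive, non-increasing function $r$ on $\R$, constant on
$(-\infty,0]$, such that $|r'|\leq r_0$ and
\begin{equation}
\label{Eq:Radius}
r(z)\leq r_02^{-n}/N_n\quad\text{for }z\geq n-1,\ n\geq1.
\end{equation}
Let $b_0(z)$ be the largest integer power of $2$ not exceeding $r(z)^3$,
and let $b(z)=\inf_{z'}(b_0(z')+\kappa|z-z'|)$. Then $b$ is
$\kappa$-Lipschitz and $r^3/2\leq b\leq r^3$. Moreover, $b=b_0$ except
within distance $r(z)$ of the points $z$ at which $b_0$ jumps.

Let $\Gamma=\{(0,0,z):z\geq0\}$ and $t(x)=r(x_3)-\dist(x,\Gamma)$. The
\emph{horn} is $\cC=\{t>0\}$. Define $\rho$ and $\sigma$ by
\eqref{Eq:Profile}, with $b=b(x_3)$, $r=r(x_3)$ and $t=t(x)$. Where
$t<r/2$, the function $\sigma=\rho$ is $\kappa$-Lipschitz, and elsewhere
$\sigma=\kappa r/4$. So this is a scale if $r_0$ is small. Since $\rho$
is bounded, the metric $d=d_\rho$ is proper.

Let $p_k=(0,0,k)$, and let $F$ be a locally uniform limit of a
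subsequence of the functions $d(0,p_k)-d(\cdot,p_k)$. On taking limits
of minimising geodesics, we obtain from each point a ray along which
$F$ increases at rate $1/\rho$. Set $E=\{F\geq0\}$, which contains $0$,
and $h=F_+$. Then (L1) and (L2) hold, and so does (L3), since $h=0$
outside the interior of $E$. Also, $E^*\subset\{F\geq-1\}$.

First, we locate the set $Z=\{F\geq-1\}\setminus\cC$. Let $x\in Z$, let
$y$ be the first point of $\overline\cC$ on a minimising geodesic from
$x$ to $p_k$, and write $r=r(y_3)$. For large $k$ in the subsequence,
\eqref{Eq:ProfEst} gives
\[
d(x,y)\leq d(0,y)+2\leq C(2+y_3)/r.
\]
On $B(y,r)\setminus\cC$, we have $\rho\leq2r^3$. Hence
$|x-y|\leq C(2+y_3)r^2\leq r/10$, by \eqref{Eq:Radius}. In the limit, we
obtain a point $y\in\overline\cC$ with the same bound and with
\begin{equation}
\label{Eq:Entry}
F(x)=F(y)-d(x,y).
\end{equation}
In particular, $E^*$ lies within $2r_0$ of $\Gamma$, and its part in
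$\{x_3\leq1\}$ has finite cost.

Fix $n\geq1$, and consider the slab $S_n=\{n\leq x_3\leq n+1\}$. There,
$Z$ lies in a shell of thickness $Cnr^2$ about the horn. This shell has
cost at most $Cr\cdot nr^2/r^3=Cn$ per unit of height. We show that all
of $E^*\cap S_n$, apart from a set whose cost is summable in $n$, is
covered by non-overlapping flat cubes of size $N_n$.

By \eqref{Eq:ProfEst}, the cost of $\cC\cap S_n$ is at most
$C\sup_{S_n}r\log(1/r)$, which is summable. Next, cut $S_n$ at the
heights where $b_0$ jumps, and discard the points within $10r$ of these
cuts or of the two faces of $S_n$. The values of $r$ at the cuts
decrease geometrically, so the discarded part of the shell has cost at
most $Cn\,r(n-1)$, which is summable. If $x\in Z$ is a remaining point,
then $b$ is constant on $B(x,5r)$. The points of $\overline\cC$ in this
ball are within $d$-distance $C\log(1/r)$ of $(0,0,x_3)$. On using
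\eqref{Eq:Entry} for one inequality, and a nearest point of
$\overline\cC$ for the other, we obtain
\[
\Big|F(x)-F(0,0,x_3)+\frac{\dist(x,\cC)}{b}\Big|\leq C\log\frac1r.
\]
Along a horizontal half-line issuing from $\Gamma$, the function
$\dist(\cdot,\cC)$ increases at rate at least $1/2$ outside $\cC$. So
the remaining points of $Z$ with $F\leq2N_n$ or
$\dist(\cdot,\cC)\leq2N_nb$ meet each such half-line in length at most
$C(N_n+\log(1/r))\,b$. Their cost is at most
$C\sup_{S_n}r\,(N_n+\log(1/r))$, which is summable by \eqref{Eq:Radius}.

Between consecutive cuts, take a grid of side $N_nb_0$. Each point of
$Z\cap S_n$ not yet discarded lies in a grid cube that is contained in
$E\setminus\overline\cC$, lies between the same cuts, and has
$\rho=\sigma=b_0$ on it. The rays cross such a cube in straight lines,
so it is flat. These cubes have total cost at most $Cn$. On applying
Theorem \ref{Thm:Thin} to each of them, we reduce this to $Cn2^{-n}$.
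The family of all these cubes, for all $n$, is locally finite, and so
the resulting landscape has finite cost.
\end{proof}

\subsection{The nodal sets}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
Apply Theorem \ref{Thm:Real} to the landscape of Proposition
\ref{Prop:Horn}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Local}]
Let $a$ and $u$ be as just constructed, let $z_0$ be a zero of $u$, and
let $R$ be large. Let $a_k$ be mollifications of $a$, so that
$1\leq a_k\leq\Lambda$. Solve $\divv(a_k\nabla u_k)=0$ in $B(z_0,4R)$
with boundary values $u$. Then $u_k$ is smooth, and $u_k\to u$ in $H^1$
and, by the De Giorgi--Nash estimate, locally uniformly.

We use the notation of \S\ref{Sec:Ell}. For large $k$, the following
hold in $B(z_0,3R)$. The zeros of $u_k$ lie in
$\{\delta_1<\delta^-<\delta_2\}$. On $\{\delta\geq\delta_1/4\}$, we have
$a_k=1$ and $|u_k|\leq3W$. On $\{\delta^-=\delta_1\}$, we have
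$|u_k|\geq\eta W/8$. The proof of \eqref{Eq:Area} then gives
\[
\cH^2(\{u_k=0\}\cap B(z_0,2R))\leq C\,m(\R^3),
\]
with $C$ independent of $R$. Since $u$ changes sign in every
neighbourhood of $z_0$, the function $u_k$ has a zero $z_k\in B(z_0,1)$
for large $k$. The pair $a_k(z_k+Rx)$, $u_k(z_k+Rx)$ then has nodal area
at most $C\,m(\R^3)/R^2$ in the unit ball, which proves the case $n=3$.
For $n>3$, we regard these as functions on $\R^n$ that do not depend on
the last $n-3$ variables.
\end{proof}

\end{document}
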